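\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\cut}[1]{\|#1\|_{\square}}

\begin{document}

\title{Symmetry Breaking in Exponential Random Graphs:\\ An Exact First-Order Transition for Repulsive Triangles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We solve the variational problem of the edge--triangle exponential random graph model with repulsive triangles, for every sufficiently negative edge parameter and every strength of repulsion. There is exactly one phase transition, and it is of first order. The optimizer is a constant graphon on one side of it and a balanced two-block graphon on the other. The solution extends to the sparse limit. There it gives the logarithmic asymptotics of the probability that $G(n,c/\sqrt n)$ is triangle-free for every $c>0$. The typical triangle-free graph changes abruptly from quasirandom to nearly bipartite at an explicit constant $c_*\approx 4.341$. The proof shows that an optimizer has only one positive eigenvalue, and then reflects its rows about the Perron eigenvector.
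\end{abstract}

\section{Introduction}

For $\beta=(\beta_0,\beta_1)\in\mathbb{R}^2$, the edge--triangle exponential random graph model (ERGM) gives a simple graph $X$ on $n$ vertices the probability
\[
\mu_\beta(X)=\frac1{Z_\beta}\exp\big(n^2\beta_0\,e(X)+n^2\beta_1\,t(X)\big)\,,
\]
where $e(X)$ and $t(X)$ are the homomorphism densities of the edge and the triangle. The model goes back to Strauss \cite{Str} and is the standard example of a network model with dependent edges. Chatterjee and Diaconis reduced its large-scale behavior to an optimization over graphons.

\begin{theorem}[Theorems 3.1 and 3.2 of \cite{CD}]\label{thm:CD}
As $n\to\infty$, $n^{-2}\log Z_\beta$ converges to
\[
\psi(\beta)=\max_W\Big\{\beta_0e(W)+\beta_1t(W)-\frac12\iint\big(W\log W+(1-W)\log(1-W)\big)\Big\}\,.
\]
For each $\eta>0$, a sample from $\mu_\beta$ is within cut distance $\eta$ of the set of maximizers with probability $1-\exp(-\Omega_{\beta,\eta}(n^2))$.
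\end{theorem}

When $\beta_1\ge0$ all maximizers are constant \cite{CD}. Much of the finer theory rests on this fact. For example, Bresler, Nagaraj and Nichani \cite{BNN} use it to show that the Glauber dynamics started from a suitable Erd\H{o}s--R\'enyi graph samples the model quickly, even at parameters where worst-case mixing is exponentially slow \cite{BBS}.

When $\beta_1<0$ the maximizer is constant for weak repulsion and is not constant for strong repulsion \cite{CD}. So a phase transition occurs in between \cite{AR}. These results do not say where the transition is, what its order is, how many transitions there are, or what the model looks like once the symmetry is broken. We answer all four questions in a half-plane. Let $B_{a,b}$ be the graphon with two blocks of measure $1/2$, value $a$ inside each block, and value $b$ between them.

\begin{theorem}\label{thm:simple}
There is a constant $\beta_*$ with the following property. For every $\beta_0\le\beta_*$ there is a number $\beta_c=\beta_c(\beta_0)<0$ such that the maximizer in Theorem~\ref{thm:CD} is unique and constant for $\beta_c<\beta_1<0$, and is unique and of the form $B_{a,b}$ with $a<b$ for $\beta_1<\beta_c$. The function $\psi(\beta_0,\cdot)$ is analytic on both intervals, and its derivative jumps at $\beta_c$. As $\beta_0\to-\infty$ we have $\beta_c\sim-\frac16c_*^2e^{-4\beta_0}$, where $c_*\approx4.341$.
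\end{theorem}

The limit $\beta_0\to-\infty$ contains a classical problem of random graph theory: how likely is $G(n,p)$ to be triangle-free? For $p\ll n^{-1/2}$ the logarithmic asymptotics are those predicted by a Poisson number of triangles \cite{JLR}. For $p\gg n^{-1/2}$ they are those of being bipartite \cite{Luc}. In the window $p=c/\sqrt n$, Jenssen, Perkins, Potukuchi and Simkin \cite{JPPS} found the rate for small $c$ and proved that a phase transition occurs at some finite $c$. Kwan and Pham \cite{KP} reduced such critical lower tails to variational problems, whose solution they left open. We obtain the answer throughout the window.

\begin{theorem}\label{thm:simple2}
Let $I_0(w)=w\log w-w+1$. For every $c>0$,
\[
\lim_{n\to\infty}\frac{\log\PP\big(G(n,c/\sqrt n)\text{ is triangle-free}\big)}{n^{3/2}}
=-\min_{0\le a\le b\le1}\Big\{\frac c4\big(I_0(a)+I_0(b)\big)+\frac{c^3}{24}\big(a^3+3ab^2\big)\Big\}\,.
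\]
The limit is analytic in $c$ except at $c_*$, where its derivative jumps.
\end{theorem}

Theorem~\ref{thm:free} also describes the conditioned graph. As $c$ crosses $c_*$, its number of edges jumps from about $0.576\,n^{3/2}$ to about $1.084\,n^{3/2}$. The fraction of its edges in a maximum cut jumps from $1/2$ to about $0.9999$.

\subsection{Overview and Proof Sketch}

After rescaling, both theorems concern a graphon $w$ that minimizes a relative entropy plus a positive multiple of $t(w)$.

\paragraph{One Positive Eigenvalue}
We perturb the measure on the vertex set and keep $w$ fixed. Any two vertices of a triangle are adjacent, so the Euler--Lagrange equation turns the second variation into a pointwise function of $w$. Its sign shows that $w$ is negative semidefinite on functions of mean zero. Thus $w=u\otimes u-K$, where $u$ is the Perron eigenvector and $K$ is positive semidefinite.

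\paragraph{Reflecting the Rows}
Put $w'=u\otimes u+K$. A vertex that exchanges its row of $w$ for its row of $w'$ lies in the same number of triangles as before. By optimality, the exchange cannot lower the entropy cost. On the other hand, the average change in cost is a series in the odd pointwise powers of $K/(u\otimes u)$. The Schur product theorem gives a sign to all terms except the first. The first term measures the irregularity of the degrees, and a separate estimate shows that it has the same sign. So all the terms vanish, and this forces $w=B_{a,b}$.

\paragraph{From Sparse to Dense}
In the sparse limit the reflection argument covers every strength of repulsion. At positive density there are correction terms, which we can absorb when the rescaled repulsion is bounded. Strong repulsion is treated separately by perturbing around Mantel's theorem. What remains is calculus in two variables.

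\subsection{Discussion and Future Work}

We do not compute $\beta_*$, and we do not solve the model for all $\beta_0$. Some restriction is necessary, since the optimizers approach Tur\'an graphons with many parts when $\beta_0$ and $-\beta_1$ grow proportionally \cite{YRF}. We expect Theorem~\ref{thm:simple} to hold for all $\beta_0\le0$.

The first step of the proof uses the absence of hard constraints on subgraph densities. For this reason we settle only part of the lower tail problem for triangles (Corollary~\ref{cor:tail}). It would also be interesting to prove metastable mixing, in the sense of \cite{BNN}, for the Glauber dynamics started from the two-block model found here.

\subsection{Related Work}

Eldan and Gross \cite{EG} constructed two-block solutions of the mean-field equation for strongly repulsive triangles. In the model where the edge and triangle densities are both prescribed, $B_{a,b}$ is known to be optimal below the Erd\H{o}s--R\'enyi curve at and near edge density $1/2$ \cite{RS15,NRS}. Kenyon and Yin \cite{KY} deduced a first-order transition for the ERGM conditioned on edge density $1/2$. Radin and Sadun \cite{RS24} determined the optimizers near the boundary of the feasible region. Section~\ref{sec:strong} is in the same spirit, but it has to be uniform as the density tends to zero.

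With prescribed densities, $B_{a,b}$ is \emph{not} optimal at low edge density just below the Erd\H{o}s--R\'enyi curve, because three blocks do better \cite{NRS,DS}. Our theorem shows that the ERGM avoids these competitors. For the sparse lower tail problem see Zhao \cite{Zhao}, Kozma and Samotij \cite{KS}, and Chin \cite{Chin}. Sampling algorithms for triangle-free graphs at small and at large $c$ appear in \cite{JPPS2}.

\section{Background and Notation}

\subsection{Graphons}

A \emph{kernel} is a bounded symmetric measurable function on $[0,1]^2$, and a \emph{graphon} is a kernel with values in $[0,1]$. A kernel $U$ acts as an operator on $L^2[0,1]$. We write $U[\varphi]=\ip{\varphi}{U\varphi}$ for its quadratic form and $U_x=U(x,\cdot)$ for its rows. The operator product is $U\circ V$, whereas $U^j$ always means the \emph{pointwise} power. Thus $e(w)=w[\one]$ and $t(w)=\ip{w}{w\circ w}$.

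The cut norm is $\cut U=\sup_{S,T}|\int_{S\times T}U|$. The cut distance $\delta_\square$ is obtained by minimizing over measure-preserving relabelings, and uniqueness is always meant up to cut distance zero. We use the following standard facts \cite{Lov,CD}. Graphons form a compact space under $\delta_\square$. We have $|t(w)-t(w')|\le3\cut{w-w'}$. The map $w\mapsto\iint I(w)$ is lower semicontinuous for continuous convex $I$. Finally, by Mantel's theorem, $t(w)=0$ implies $e(w)\le1/2$, with equality only for $B_{0,1}$.

\subsection{The Rescaled Variational Problem}

For $0<p\le1/2$ and $0\le w\le1/p$ let
\[
I_p(w)=w\log w+\frac{1-pw}{p}\log\frac{1-pw}{1-p}\,.
\]
Its limit as $p\to0$ is $I_0$. For all $p\in[0,1/2]$ the function $I_p$ is nonnegative, vanishes only at $1$, and satisfies
\begin{equation}\label{eq:Ip}
I_p'(w)=\log w-\log\frac{1-pw}{1-p}\,,\qquad I_p''(w)\ge\frac1w\,.
\end{equation}
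For $g>0$ we study the functional
\[
\cE_{p,g}(w)=\iint I_p(w)+\frac g3\,t(w)
\]
on graphons. It attains its minimum, which we call $m_p(g)$.

To connect this with Theorem~\ref{thm:CD}, let $\beta_0\le0$ and $\beta_1<0$, and put
\begin{equation}\label{eq:dict}
p=\frac{e^{2\beta_0}}{1+e^{2\beta_0}}\,,\qquad g=-6\beta_1p^2\,,\qquad W=pw\,.
\end{equation}
The objective in Theorem~\ref{thm:CD} becomes $-\frac12\log(1-p)-\frac p2\cE_{p,g}(w)$. If $w>1$ on a set of positive measure, then replacing $w$ by $\min(w,1)$ strictly lowers $\cE_{p,g}$. Hence the maximizers are exactly $p$ times the minimizers of $\cE_{p,g}$ over graphons, and
\begin{equation}\label{eq:psi}
\psi(\beta)=-\tfrac12\log(1-p)-\tfrac p2\,m_p(g)\,.
\end{equation}

\subsection{Positive Kernels}

We call a kernel $R$ \emph{positive} if $R[\varphi]\ge0$ for all $\varphi$. In that case $R[\,\cdot\,]^{1/2}$ is a seminorm. The following form of the Schur product theorem is proved in Appendix~\ref{app}.

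\begin{lemma}\label{lem:feature}
Let $R$ be a positive kernel with $R\le r$ almost everywhere. There is a measurable $z:[0,1]\to\ell^2$ with $\|z(x)\|^2\le r$ and $R(x,y)=\ip{z(x)}{z(y)}$ almost everywhere. In particular $|R|\le r$, and for every $j\ge1$,
\[
0\le R^j[\varphi]=\Big\|\int\varphi(x)\,z(x)^{\otimes j}dx\Big\|^2\le r^j\|\varphi\|_1^2\,.
\]
\end{lemma}

\section{Main Results}\label{sec:results}

On two-block graphons the functional is
\[
F_{p,g}(a,b):=\cE_{p,g}(B_{a,b})=\frac{I_p(a)+I_p(b)}2+\frac g{12}\big(a^3+3ab^2\big)\,.
\]
Its critical points are the solutions of
\begin{equation}\label{eq:crit}
I_p'(a)=-\tfrac g2\,(a^2+b^2)\,,\qquad I_p'(b)=-g\,ab\,.
\end{equation}
Exactly one solution has $a=b$, and we denote the common value by $q=q(p,g)$.

\begin{theorem}\label{thm:main}
There are $p_0\in(0,1/2)$ and an analytic function $g_c:[0,p_0]\to(0,\infty)$ such that the following hold for all $p\in[0,p_0]$ and $g>0$.
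\begin{enumerate}
\item Every minimizer of $\cE_{p,g}$ has the form $B_{a,b}$ with $0<a\le b<1$.
\item For $g<g_c(p)$ the only minimizer is the constant $q$. For $g>g_c(p)$ the minimizer is unique and has $a<b$. At $g=g_c(p)$ there are exactly two minimizers, one of each kind.
\item The function $m_p$ is analytic except at $g_c(p)$, where its derivative jumps.
\end{enumerate}
\end{theorem}

Define $c_*=\sqrt{g_c(0)}$. Theorem~\ref{thm:simple} follows from Theorem~\ref{thm:main}, \eqref{eq:dict} and \eqref{eq:psi}.

For $p=0$ the solution is explicit. The constant solves $q=e^{-gq^2}$. Subtracting the equations \eqref{eq:crit} gives $\log(b/a)=g(b-a)^2/2$. So the critical points with $a<b$ are parametrized by $x=\log(b/a)>0$:
\begin{equation}\label{eq:param}
b=\exp\Big(-\frac{x}{\cosh x-1}\Big)\,,\qquad a=be^{-x}\,,\qquad g=\gamma(x):=\frac{2x}{(1-e^{-x})^2}\exp\Big(\frac{2x}{\cosh x-1}\Big)\,.
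\end{equation}
We will see that $F_{0,g}(a,b)=F_{0,g}(q,q)$ at exactly one point $x_*$ of this curve, and that $g_c(0)=\gamma(x_*)$. Numerically $x_*\approx9.39$ and $g_c(0)\approx18.84$. The coexisting minimizers have $q_*\approx0.265$ and $(a_*,b_*)\approx(8.3\cdot10^{-5},\,0.998)$. These decimal values are not used in the proofs.

We identify a graph with the step kernel of its adjacency matrix.

\begin{theorem}\label{thm:free}
For every $c>0$,
\[
\log\PP\big(G(n,c/\sqrt n)\text{ is triangle-free}\big)=-\Big(\frac c2\,m_0(c^2)+o(1)\Big)n^{3/2}\,.
\]
Suppose $c\ne c_*$, let $B_{a,b}$ be the minimizer of $\cE_{0,c^2}$, and let $G$ be $G(n,c/\sqrt n)$ conditioned on being triangle-free. Then $\delta_\square\big(\frac{\sqrt n}{c}G,B_{a,b}\big)\to0$ in probability.
\end{theorem}

In particular, with high probability $G$ has $(c(a+b)/4+o(1))n^{3/2}$ edges, and a maximum cut contains a fraction $b/(a+b)+o(1)$ of them. Theorems~\ref{thm:main} and~\ref{thm:free} together give Theorem~\ref{thm:simple2}.

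We also record a consequence for the sparse lower tail problem, which is to minimize $\iint I_0(w)$ subject to $t(w)\le r^3$. Zhao \cite{Zhao} showed that the constant $r$ is optimal for $r\ge0.466\ldots$ and is not optimal for $0<r<0.209\ldots$.

\begin{corollary}\label{cor:tail}
For $q_*\le r<1$ the constant $r$ is the unique solution of the sparse lower tail problem. For $0<r^3\le t(B_{a_*,b_*})$ the solution is unique and has the form $B_{a,b}$ with $a<b$.
\end{corollary}

\begin{proof}
As $g$ runs over $(0,g_c(0)]$ and over $[g_c(0),\infty)$, the triangle densities of the minimizers cover the two stated ranges of $r^3$. Suppose that a minimizer of $\cE_{0,g}$ has triangle density $r^3$. Then every solution of the constrained problem also minimizes $\cE_{0,g}$ and has triangle density $r^3$. Now apply Theorem~\ref{thm:main}. At $g_c(0)$ the two minimizers have different triangle densities, since the derivative of $m_0$ jumps there.
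\end{proof}

\section{Optimality Conditions}

Fix $p\in[0,1/2]$, $g>0$ and a minimizer $w$. For a bounded function $f\ge0$ on $[0,1]$ with $pf\le1$, define the cost of a vertex with row $f$ by
\[
\Psi(f)=\int I_p(f)+\frac g2\,w[f]\,.
\]
Also put $\ell=\log\frac{1-pw}{1-p}$. The first condition below is the Euler--Lagrange equation of \cite{CD}. The second is the principle from \cite{RS24} that all rows of an optimizer have optimal ``worth''.

\begin{lemma}\label{lem:opt}
The minimizer $w$ has the following properties.
\begin{enumerate}
\item $I_p'(w)=-g\,w\circ w$ almost everywhere. In particular $e^{-g}\le w<1$.
\item $\Psi(w_x)=\inf\Psi$ for almost every $x$.
\item If $\int\varphi=0$, then $w[\varphi]\le0$ and $\ell[\varphi]\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Compare $w$ with $w+\epsilon(\tilde w-w)$ for a graphon $\tilde w$. Using the convexity of $I_p$ and letting $\epsilon\to0$, we find that $w$ minimizes $\iint(I_p(\tilde w)+g\,\tilde w\cdot(w\circ w))$ over all $\tilde w$. Pointwise minimization gives the equation. Since $I_p'(w)\le\log w$ on $(0,1]$, we get $w\ge e^{-g}$. Then $w\circ w>0$, so $w<1$.

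(2) Truncating $f$ at $1$ does not increase $\Psi(f)$, so let $0\le f\le1$. Take a set $S$ of measure $\epsilon$. Replace the rows and columns of $w$ indexed by $S$ with $f$, and put $0$ on $S\times S$. The functional changes by
\[
2\int_S\big(\Psi(f)-\Psi(w_x)\big)dx+O(\epsilon^2)\,.
\]
This is nonnegative for every $S$, so $\operatorname{ess\,sup}_x\Psi(w_x)\le\Psi(f)$.

(3) By approximation we may take $\varphi$ bounded. For small $|\epsilon|$, the measure $(1+\epsilon\varphi)dx$ is a probability measure, and its distribution function transports $w$ to a new graphon. The value of $\cE_{p,g}$ on that graphon is a cubic polynomial in $\epsilon$ with a local minimum at $0$. So its quadratic coefficient is nonnegative. By (1), that coefficient is
\[
\big(I_p(w)+g\,w\cdot(w\circ w)\big)[\varphi]=\big(I_p(w)-wI_p'(w)\big)[\varphi]\,.
\]
If $p=0$, the last kernel is $1-w$ and $\ell=0$, which proves the claim.

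If $p>0$, the kernel is $\ell/p$, so $\ell[\varphi]\ge0$ whenever $\int\varphi=0$. Centering the rows and columns of $\ell$ gives $\ell(x,y)=\ell_0(x,y)+h(x)+h(y)$ with $\ell_0$ positive. By Lemma~\ref{lem:feature}, the kernel
\[
\frac{1-pw}{1-p}=e^{\ell}=(e^h\otimes e^h)\sum_{j\ge0}\frac{\ell_0^j}{j!}
\]
is positive (this is Schoenberg's classical argument). Testing it on $\varphi$ gives $w[\varphi]\le0$.
\end{proof}

\section{The Reflection Argument}\label{sec:reflect}

\subsection{Key Theorem}

\begin{theorem}\label{thm:key}
For every $g_1<\infty$ there is $p_1\in(0,1/2)$ such that, for $p\in[0,p_1]$ and $g\in(0,g_1]$, every minimizer of $\cE_{p,g}$ has the form $B_{a,b}$ with $a\le b$. In particular, for $p=0$ this holds for all $g>0$.
\end{theorem}

The rest of this section proves the theorem. Let $w$ be a minimizer and let $\lambda$ be its largest eigenvalue, so that $e^{-g}\le\lambda\le1$. Let $u\ge0$ be a corresponding eigenfunction with $\|u\|_2^2=\lambda$. Denote its mean and variance by
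\[
s=\int u\,,\qquad v=\int(u-s)^2=\lambda-s^2\,.
\]
From $u=wu/\lambda$ and Lemma~\ref{lem:opt}(1), the function $u$ is bounded away from zero, and
\begin{equation}\label{eq:ubound}
u\le s/\lambda\le\lambda^{-1/2}\le e^{g/2}\,.
\end{equation}
Define
\[
K=u\otimes u-w\,,\qquad R=\frac{K}{u\otimes u}\,,\qquad k=K[\one]=R[u]\,.
\]

\begin{lemma}\label{lem:perron}
The kernels $K$ and $R$ are positive, $Ku=0$, and $\|R\|_\infty<1$. Moreover $v\le s\sqrt k$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:opt}(3), $w$ is negative semidefinite on a hyperplane. So $\lambda$ is its only positive eigenvalue, counted with multiplicity. Hence $K$ is positive and $Ku=0$. Then $R$ is positive too. Since $R=1-w/(u\otimes u)$ is bounded above by a constant less than $1$, Lemma~\ref{lem:feature} gives $\|R\|_\infty<1$. Finally, $u-s$ has mean zero, so
\[
0\ge w[u-s]=\ip{u}{u-s}^2-K[u-s]=v^2-s^2k\,.\qedhere
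\]
\end{proof}

We have $w=(u\otimes u)(1-R)$. Its \emph{reflection} is the nonnegative kernel
\[
w'=u\otimes u+K=(u\otimes u)(1+R)\,.
\]
By \eqref{eq:ubound}, $w'\le2e^g$. We take $p_1\le e^{-g_1}/4$, so that $pw'\le1/2$.

\begin{lemma}\label{lem:noimprove}
$\iint I_p(w')\ge\iint I_p(w)$.
\end{lemma}

\begin{proof}
The rows of $w$ and $w'$ are $u(x)u\mp K_x$. For almost every $x$ we have $\ip{K_x}{wu}=\lambda\,(Ku)(x)=0$, and therefore $w[w'_x]=w[w_x]$. Lemma~\ref{lem:opt}(2) now gives $\int I_p(w'_x)\ge\int I_p(w_x)$. Integrate over $x$.
\end{proof}

We will prove the opposite inequality, with a gain proportional to
\[
\cD=k+\sum_{j=3,5,7,\dots}\frac{R^j[u]}{j(j-1)}\,.
\]
Every term of $\cD$ is nonnegative by Lemma~\ref{lem:feature}.

\subsection{Reflection Lowers the Sparse Entropy}

\begin{lemma}\label{lem:sparse}
$\iint\big(I_0(w')-I_0(w)\big)\le-2\lambda\cD$.
\end{lemma}

\begin{proof}
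For $P>0$ and $|r|<1$, Taylor expansion gives
\[
I_0\big(P(1+r)\big)-I_0\big(P(1-r)\big)=2Pr\log P-2P\sum_{j=3,5,\dots}\frac{r^j}{j(j-1)}\,.
\]
Apply this with $P=u(x)u(y)$ and $r=R(x,y)$, and integrate:
\[
\frac12\iint\big(I_0(w')-I_0(w)\big)=2\ip{\one}{K\log u}-\sum_{j=3,5,\dots}\frac{R^j[u]}{j(j-1)}\,.
\]
As $\lambda\le1$, it remains to show that $2\ip{\one}{K\log u}\le-\lambda k$.

Let $\theta=u/s-1-\log(u/s)$, which is nonnegative. Since $Ku=0$ and $s\le1$,
\begin{equation}\label{eq:linear}
\ip{\one}{K\log u}=(\log s-1)k-\ip{\one}{K\theta}\le-k+\sqrt{k\,K[\theta]}\,.
\end{equation}
Because $|K|\le u\otimes u$, we have
\[
\sqrt{K[\theta]}\le\int u\theta=\frac vs-\int u\log\frac us\,.
\]
Both $u$ and $s$ lie in $(0,s/\lambda]$, and on this interval $y\log y$ has second derivative at least $\lambda/s$. Hence $\int u\log(u/s)\ge\lambda v/(2s)$. Together with Lemma~\ref{lem:perron}, this gives
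\[
\sqrt{K[\theta]}\le\Big(1-\frac\lambda2\Big)\frac vs\le\Big(1-\frac\lambda2\Big)\sqrt k\,.
\]
Substituting in \eqref{eq:linear} finishes the proof.
\end{proof}

\subsection{Controlling the Dense Correction}

\begin{lemma}\label{lem:dense}
There is $C=C(g_1)$ such that, for $g\le g_1$ and $p\le1/C$,
\[
\iint\big(I_p(w')-I_p(w)\big)\le\iint\big(I_0(w')-I_0(w)\big)+Cp\,\cD\,.
\]
\end{lemma}

\begin{proof}
Up to an additive constant,
\[
I_p(y)=I_0(y)+y\log(1-p)+\sum_{i\ge2}\frac{p^{i-1}y^i}{i(i-1)}\,.
\]
The linear term contributes $2k\log(1-p)\le0$. For the other terms,
\begin{equation}\label{eq:powers}
\iint\big((w')^i-w^i\big)=2\sum_{j\le i,\ j\text{ odd}}\binom ijR^j[u^i]\,.
\end{equation}
To estimate $R^j[u^i]$, we use Taylor's theorem and \eqref{eq:ubound} to write
\[
u^i=s^{i-1}u+(i-1)s^{i-1}(u-s)+h_i\,,\qquad|h_i|\le i^2e^{gi/2}(u-s)^2\,.
\]
For odd $j$ we have $R^j[u]\le j^2\cD$ by definition. Lemmas~\ref{lem:feature} and~\ref{lem:perron} give
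\[
R^j[h_i]\le\|h_i\|_1^2\le i^4e^{gi}v^2\le i^4e^{gi}k\,.
\]

For the middle piece $\varphi=u-s$ we use the Euler--Lagrange equation. By \eqref{eq:Ip} it reads
\[
g\,(w\circ w)(x,y)=-\log u(x)-\log u(y)+\sum_{j\ge1}\frac{R(x,y)^j}{j}+\ell(x,y)\,.
\]
Test this on $\varphi$. The first two terms drop out because $\int\varphi=0$, and $\ell[\varphi]\ge0$. So $R^j[\varphi]\le jg\|w\varphi\|_2^2$ for every $j$. Now $w\varphi=vu+sK\one$, and the two summands are orthogonal. The operator norm of $K$ is at most $\lambda$, because $|K|\le u\otimes u$. Therefore
\[
\|w\varphi\|_2^2=\lambda v^2+s^2\|K\one\|_2^2\le2\lambda s^2k\le2k\,.
\]

The triangle inequality for $R^j[\,\cdot\,]^{1/2}$ now yields $R^j[u^i]\le C_1^i\cD$ for all odd $j\le i$, where $C_1$ depends only on $g_1$. So \eqref{eq:powers} is at most $(2C_1)^i\cD$. Summing the geometric series gives the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:key}}

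Choose $p_1$ so small that also $Cp_1\le e^{-g_1}$. Lemmas~\ref{lem:noimprove}, \ref{lem:sparse} and~\ref{lem:dense} give $0\le(-2\lambda+Cp)\cD\le-\lambda\cD$. Hence $\cD=0$. Then $k=0$, so $v=0$ by Lemma~\ref{lem:perron}, and $u$ is the constant $\sqrt\lambda$. Moreover $R^j[\one]=0$ for every odd $j$.

Write $R(x,y)=\ip{z(x)}{z(y)}$ as in Lemma~\ref{lem:feature}, and let $\nu$ be the law of $z(x)$ for uniform $x$. All odd moments of $\nu$ vanish. Since $\nu$ has bounded support, it is invariant under $z\mapsto-z$. Let $\Sigma$ be its covariance operator. The Euler--Lagrange equation becomes
\[
I_p'\big(\lambda(1-\ip{z}{z'})\big)=-g\lambda^2\big(1+\ip{z}{\Sigma z'}\big)\,.
\]
By continuity this holds for all $z,z'$ in the support of $\nu$. Add the equations for $(z,z')$ and $(z,-z')$. With $r=\ip{z}{z'}$ we get
\[
\log\frac{\lambda^2(1-p)^2(1-r^2)}{(1-p\lambda)^2-p^2\lambda^2r^2}=-2g\lambda^2\,.
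\]
The left side is strictly decreasing in $r^2$, because $p\lambda<1/2$. So $|\ip{z}{z'}|$ has the same value $\rho$ for all pairs in the support, including pairs with $z=z'$. By the equality case of Cauchy--Schwarz, the support is $\{z_0,-z_0\}$ for some $z_0$, possibly zero. By symmetry the two points have equal mass. Thus $w=B_{a,b}$ with $a=\lambda(1-\rho)$ and $b=\lambda(1+\rho)$. \qed

\section{Strong Repulsion}\label{sec:strong}

The constant $p_1$ in Theorem~\ref{thm:key} depends on $g_1$. The next lemma covers all large $g$ at once.

\begin{lemma}\label{lem:strong}
There is $g_1$ such that, for all $p\in[0,1/2]$ and $g\ge g_1$, the minimizer of $\cE_{p,g}$ is unique and equals $B_{a,b}$ with $a<b$. The Hessian of $F_{p,g}$ at $(a,b)$ is positive definite.
\end{lemma}

\begin{proof}
Consider any sequence of parameters and minimizers $w$ with $g\to\infty$. It is enough to prove the conclusions for all late terms of some subsequence. So we may assume that $p$ converges and that, after relabeling, $w$ converges in cut norm. Asymptotic notation refers to this sequence.

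\emph{The limit.} Comparison with $B_{0,1}$ gives $\cE_{p,g}(w)\le I_p(0)/2$, where $1\le I_p(0)\le2\log2$. So the limit graphon has no triangles. By Mantel's theorem applied to its support, it vanishes on a set of measure at least $1/2$. Lower semicontinuity then shows that this measure is exactly $1/2$ and that the limit equals $1$ elsewhere. Hence the limit is $B_{0,1}$, say with blocks $A_1,A_2$. It is $\{0,1\}$-valued, so the convergence holds in $L^1$. It follows that $\iint I_p(w)=I_p(0)/2+o(1)$ and $g\,t(w)=o(1)$.

\emph{The rows.} By Lemma~\ref{lem:opt}(2), almost every row $f$ of $w$ satisfies
\[
\Psi(f)=\iint I_p(w)+\tfrac g2\,t(w)=\tfrac12I_p(0)+o(1)\,.
\]
In particular $w[f]=O(1/g)$, so $\int_{A_1}f\cdot\int_{A_2}f=o(1)$ uniformly in $f$. If the first factor is the smaller one, then $\int_{A_1}I_p(f)=I_p(0)/2-o(1)$, and so $\int_{A_2}I_p(f)=o(1)$. The other case is symmetric. Thus $[0,1]$ splits into classes $V_1,V_2$ whose rows are uniformly within $o(1)$ in $L^1$ of $\one_{A_2}$ and $\one_{A_1}$, respectively. Inside each class $w\circ w\ge1/3$, so Lemma~\ref{lem:opt}(1) gives
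\[
w\le\epsilon:=2e^{-g/3}\qquad\text{on }(V_1\times V_1)\cup(V_2\times V_2)\,.
\]

\emph{Two blocks.} Let $f,f'$ be rows from the same class. Let $d_1$ and $d_2$ be the $L^2$ norms of $f-f'$ on that class and on the other class. The Euler--Lagrange equation gives $I_p'(f)-I_p'(f')=-g\,w(f-f')$. Multiply by $f-f'$, integrate, and use $I_p''(y)\ge1/y$:
\[
\epsilon^{-1}d_1^2+d_2^2\le-g\,w[f-f']\le g\big(\epsilon d_1^2+\epsilon d_2^2+2d_1d_2\big)\,.
\]
Since $g^2\epsilon\to0$, this forces $f=f'$. So $w$ is a two-block graphon. Call its block sizes $\pi_1,\pi_2$, its diagonal values $a_1,a_2\le\epsilon$, and its off-diagonal value $b$. As $e(w)\to1/2$, we have $b\to1$.

\emph{Symmetry.} The Euler--Lagrange equations on the diagonal blocks give
\[
I_p'(a_1)-I_p'(a_2)=-g\big(\pi_1a_1^2-\pi_2a_2^2+(\pi_2-\pi_1)b^2\big)\,.
\]
The left side has absolute value at least $|a_1-a_2|/\epsilon$, so $|a_1-a_2|=O(g\epsilon)|\pi_1-\pi_2|$. A row of the first class has cost
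\[
\pi_1I_p(a_1)+\pi_2I_p(b)+\tfrac g2\big(\pi_1^2a_1^3+2\pi_1\pi_2a_1b^2+\pi_2^2a_2b^2\big)\,.
\]
By Lemma~\ref{lem:opt}(2), this is unchanged when the indices are exchanged. Since $|I_p'|\le g$ between $a_1$ and $a_2$, we obtain
\[
|\pi_1-\pi_2|\big(I_p(a_1)-I_p(b)\big)=O\big(g|a_1-a_2|+g\epsilon|\pi_1-\pi_2|\big)=O(g^2\epsilon)|\pi_1-\pi_2|\,.
\]
Here $I_p(a_1)-I_p(b)\ge1-o(1)$. Hence $\pi_1=\pi_2$ and $a_1=a_2$.

\emph{Uniqueness.} The Hessian of $2F_{p,g}$ is
\begin{equation}\label{eq:hess}
H=\begin{pmatrix}I_p''(a)+ga&gb\\ gb&I_p''(b)+ga\end{pmatrix}.
\end{equation}
On the convex set $(0,\epsilon]\times(0,1]$ its determinant is at least $\epsilon^{-1}-g^2>0$. So $F_{p,g}$ is strictly convex there and has at most one minimizer in that set.
\end{proof}

\section{Proof of Main Result, Theorem~\ref{thm:main}}

We first solve the two-variable problem at $p=0$. The following fact about the curve \eqref{eq:param} is proved in Appendix~\ref{app}.

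\begin{lemma}\label{lem:curve}
There is $x_0>0$ such that $\gamma'<0$ on $(0,x_0)$ and $\gamma'>0$ on $(x_0,\infty)$. Along the curve \eqref{eq:param}, the matrix \eqref{eq:hess} with $p=0$ satisfies $\det H=(\cosh x-1)\gamma'(x)$.
\end{lemma}

\begin{lemma}\label{lem:twovar}
There is $x_*>x_0$ such that, with $g_*=\gamma(x_*)$, the minimizers of $\cE_{0,g}$ are as follows. For $g<g_*$ there is only the constant $q$. For $g>g_*$ there is only the graphon $B_{a,b}$ given by \eqref{eq:param} with $x>x_*$ and $\gamma(x)=g$. At $g_*$ both occur, and the difference of their values has nonzero derivative in $g$. The matrix $H$ is positive definite at all of these minimizers.
\end{lemma}

\begin{proof}
Along \eqref{eq:param} put
\[
\bar e=\frac{a+b}2\,,\qquad d=\frac{b-a}2\,,\qquad\tau=t(B_{a,b})=\bar e^3-d^3\,,\qquad\Delta(x)=F_{0,g}(a,b)-F_{0,g}(q,q)\,,
\]
where $g=\gamma(x)$. Both points are critical, so
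\begin{equation}\label{eq:envelope}
\Delta'(x)=\tfrac13\gamma'(x)\,(\tau-q^3)\,.
\end{equation}
By \eqref{eq:crit}, the two critical values are $1-\bar e-\frac23g\tau$ and $1-q-\frac23gq^3$. If $\tau\ge q^3$, then $\bar e>q$ and so $\Delta<0$. Consequently $\tau<q^3$ at every zero of $\Delta$.

We have $gd^2=x/2$ and $d/\bar e=\tanh(x/2)$. Since $q$ is the best constant, Taylor expansion of $I_0$ at $\bar e$ gives
\[
\Delta\ge F_{0,g}(a,b)-F_{0,g}(\bar e,\bar e)\ge\frac{d^2}{2\bar e}-\frac{gd^3}3=d\Big(\frac{\tanh(x/2)}2-\frac x6\Big)\,.
\]
This is positive for small $x$. As $x\to\infty$, the two critical values tend to $1/2$ and $1$. So $\Delta$ has a first zero $x_*$.

If $x_*\le x_0$, then \eqref{eq:envelope} and Lemma~\ref{lem:curve} give $\Delta'>0$ just to the left of $x_*$, which is impossible at a first zero. So $x_*>x_0$. On $(x_0,\infty)$ every zero has $\Delta'<0$. Hence $x_*$ is the only zero, it is simple, and $\Delta<0$ beyond it.

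By Theorem~\ref{thm:key} and Lemma~\ref{lem:opt}(1), a minimizer is either the constant $q$ or a point of the curve with $\Delta\le0$, that is, with $x\ge x_*$. The map $\gamma$ is an increasing bijection from $[x_*,\infty)$ to $[g_*,\infty)$. This gives the list of minimizers. At the two-block minimizers $H$ is positive definite by Lemma~\ref{lem:curve}. At $(q,q)$ its eigenvalues are $1/q$ and $1/q+2gq$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}, Part 1}

Take $g_1>g_*+1$ so large that Lemma~\ref{lem:strong} applies for all $g\ge g_1-1$. Let $p_0$ be at most the corresponding $p_1$ of Theorem~\ref{thm:key}. These two results cover all $g>0$. The strict bounds $0<a$ and $b<1$ come from Lemma~\ref{lem:opt}(1). \qed

\subsection{Proof of Theorem~\ref{thm:main}, Parts 2 and 3}

For $g\ge g_1-1$ the minimizer is unique, nonconstant and nondegenerate by Lemma~\ref{lem:strong}. Uniqueness makes it continuous in $g$, and the implicit function theorem makes it analytic.

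For $g\in[0,g_1]$, all minimizers of $F_{p,g}$ lie in $[e^{-g_1},1]^2$. Near this square, $F_{p,g}(a,b)$ is jointly analytic in $(p,g,a,b)$ for small $|p|$. By Lemma~\ref{lem:twovar} and the implicit function theorem, the two branches of nondegenerate critical points at $p=0$ extend analytically, and locally uniquely, to small $p$. The first branch is the constant $q(p,g)$. The second has $a<b$ and is defined for $g\in[g_*-\eta,g_1]$, for some $\eta>0$.

By compactness, after decreasing $p_0$, every minimizer is close to a minimizer for $p=0$ and a nearby value of $g$. So it lies on one of the two branches. At $p=0$ the difference of the values on the branches has exactly one zero in $[g_*-\eta,g_1]$, and this zero is simple. The same is therefore true for small $p$, and the zero $g_c(p)$ is analytic in $p$. This proves Part 2. Near $g_c(p)$, the function $m_p$ is the minimum of two analytic functions that cross with different slopes. This proves Part 3. \qed

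\begin{remark}
The proof of Lemma~\ref{lem:opt} compares $w$ only with graphons arbitrarily close to it. So Theorem~\ref{thm:key} holds for all local minimizers in the cut metric, which are the candidates for metastable states at the level of graphons. By Lemma~\ref{lem:curve}, $\cE_{0,g}$ has at most two of them.
\end{remark}

\section{Proof of Theorem~\ref{thm:free}}

Variational principles for lower tails at this density are due to Kwan and Pham \cite{KP}, in much greater generality. We include a direct proof of the case we need, in the normalization of this paper. It combines a random exposure of the edges, as in \cite{CE}, with entropy estimates in the spirit of \cite{KS} and a weighted form of the triangle-free process \cite{Boh}.

\subsection{An Entropy Identity}

Let $g=c^2$ and $\zeta=c/(\sqrt n-c)$, so that $\zeta^2n\to g$. A pair of vertices is \emph{open} in a triangle-free graph $A$ if it is not an edge and adding it creates no triangle. For $s\in[0,1]$ define
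\[
Z_s(A)=\sum_{G\supseteq A\text{ triangle-free}}\big((1-s)\zeta\big)^{|G\setminus A|}\,,\qquad
\omega_s^A(f)=\frac{Z_s(A+f)}{Z_s(A)}
\]
for open pairs $f$, and put $\omega_s^A=0$ on all other pairs and on the diagonal. Deleting $f$ shows that $\omega_s^A(f)\le1$, so $\omega_s^A$ is a step graphon. We have $Z_1(A)=1$ and $\partial_s\log Z_s(A)=-\zeta\sum_f\omega^A_s(f)$. The probability of being triangle-free is $(1+\zeta)^{-\binom n2}Z_0(\emptyset)$. Write it as $\exp(-\frac12\zeta n^2L_n)$. We must show that $L_n\to m_0(g)$.

Consider a process $(H_s)$ that starts from the empty graph and adds each open pair $f$ at rate $\zeta\rho_s(f)$. Here $\rho_s$ is a step graphon that depends on $(s,H_s)$ and vanishes off the open pairs. With $\omega_s=\omega_s^{H_s}$, integrating the derivative of $\E\log Z_s(H_s)$ gives
\[
\log Z_0(\emptyset)=\zeta\int_0^1\E\sum_{f\text{ open}}\big(\omega_s(f)-\rho_s(f)\log\omega_s(f)\big)\,ds\,.
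\]
Each summand is at least $1-I_0(\rho_s(f))$, with equality when $\rho_s(f)=\omega_s(f)$. Since $I_0(0)=1$, we get
\begin{equation}\label{eq:control}
L_n\le\int_0^1\E\iint I_0(\rho_s)\,ds+o(1)\,,\qquad\text{with equality if }\rho_s=\omega_s\,.
\end{equation}

\subsection{Upper Bound on \texorpdfstring{$L_n$}{Ln}}

Take a minimizer $B_{a,b}$ of $\cE_{0,g}$, and round its blocks to obtain a step graphon $w$ on $n$ vertices. Then $\log w=-g\,w\circ w+O(1/n)$. Run the process with $\rho_s=w^{1-s^2}$ on the open pairs. Put
\[
A_s=H_s/\zeta\,,\qquad d(s)=\cut{A_s-sw}+\cut{\rho_s-w}\,.
\]
We claim that $\sup_sd(s)\to0$ in probability.

The drift of $A_s$ is $\rho_s$. A pair stops being open when it is added or when its ends acquire a common neighbor. So the drift of $\rho_s$ is
\[
\rho_s\cdot\Big(-2s\log w-\zeta^2n\,(A_s\circ\rho_s+\rho_s\circ A_s)-\zeta\rho_s\Big)\,.
\]
For a kernel $U$ and a graphon $V$, both $U\circ V$ and $V\circ U$ have $L^1$ norm at most $2\cut U$. Hence $\|A_s\circ\rho_s-s\,w\circ w\|_1\le2d(s)$. It follows that the drift of $\rho_s$ has $L^1$ norm $O(d(s))+o(1)$.

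To handle the martingale parts, stop the process if some degree exceeds $3c\sqrt n$. This has probability $o(1)$, because all rates are at most $\zeta$. Fix vertex sets $S,T$. Until the stopping time, the integrals of $A_s$ and $\rho_s$ over $S\times T$ have jumps of size $O(n^{-3/2})$, and the total jump rate is $O(n^{3/2})$. By Bernstein's inequality for martingales, their martingale parts ever exceed a fixed $\eta>0$ in absolute value with probability $\exp(-\Omega_\eta(n^{3/2}))$. This survives a union bound over the $4^n$ choices of $(S,T)$. So with high probability $d(s)\le o(1)+O(\int_0^sd(r)\,dr)$ for all $s$. Gr\"onwall's inequality proves the claim.

Finally, $I_0(\rho_s)=1-\rho_s+(1-s^2)\rho_s\log w$, and $\log w$ is constant on each pair of blocks. By the claim and \eqref{eq:control},
\[
L_n\le\iint\Big(1-w+\frac23\,w\log w\Big)+o(1)=\iint I_0(w)+\frac g3\,t(w)+o(1)=m_0(g)+o(1)\,.
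\]

\subsection{Lower Bound and Typical Structure}

Let $G$ be the conditioned random graph. Give its edges independent uniform labels in $[0,1]$, and let $H_s$ consist of the edges with label at most $s$. Again put $A_s=H_s/\zeta$. Given the history up to time $s$, the law of $G$ is proportional to the summands of $Z_s(H_s)$. Therefore
\begin{equation}\label{eq:posterior}
\omega_s(f)=\PP(f\text{ is open in }G\mid H_s)\,,\qquad(1-s)\,\omega_s=\E[A_1-A_s\mid H_s]\,.
\end{equation}
Thus $\omega_s(f)$ is a martingale, and the process adds $f$ at rate $\zeta\omega_s(f)$. By \eqref{eq:control}, $L_n=\int_0^1J(s)\,ds+o(1)$, where $J(s)=\E\iint I_0(\omega_s)$.

Since $\omega_s(f)$ is a martingale, a jump of it from $y$ to $y'$ contributes its rate times $I_0(y')-I_0(y)-I_0'(y)(y'-y)$ to the drift of $I_0(\omega_s(f))$. This expression is nonnegative, and it equals $y$ when $y'=0$. We keep only the jumps in which a new edge and an edge of $H_s$ form a path joining the ends of $f$. Summing over $f$ gives
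\begin{equation}\label{eq:Jprime}
J'(s)\ge2\zeta^2n\,\E\ip{A_s}{\omega_s\circ\omega_s}\,.
\end{equation}

By \eqref{eq:posterior} at $s=0$ we have $\E|G|\le\zeta n^2$. Hoeffding's inequality for the labels, with a union bound over pairs of vertex sets, then gives $\E\cut{A_s-sA_1}=O(n^{-1/4})$. By \eqref{eq:posterior},
\[
(1-s)(s\omega_s-A_s)=\E[sA_1-A_s\mid H_s]\,.
\]
Fix a small $\epsilon>0$. Uniformly for $s\in[\epsilon,1-\epsilon]$, we conclude that $\E\cut{A_s-s\omega_s}$ and $\E\cut{\omega_s-A_1}$ tend to zero. For a kernel $U$ and a graphon $V$ we have $|\ip{U}{V\circ V}|\le\cut U$. So on this interval \eqref{eq:Jprime} becomes $J'(s)\ge2gs\,\E\,t(\omega_\epsilon)-o(1)$. Integrating twice, and using $0\le J\le1$, we obtain
\[
L_n\ge\E\,\cE_{0,g}(\omega_\epsilon)-O(\epsilon)-o(1)\ge m_0(g)-O(\epsilon)-o(1)\,.
\]
Hence $L_n\to m_0(g)$.

The same display shows that $\E\,\cE_{0,g}(\omega_\epsilon)\le m_0(g)+O(\epsilon)+o(1)$. Let $c\ne c_*$ and $\eta>0$. By compactness and lower semicontinuity, there is $\kappa>0$ such that $\cE_{0,g}\ge m_0(g)+\kappa$ at cut distance at least $\eta$ from the unique minimizer $B_{a,b}$. Markov's inequality and $\E\cut{\omega_\epsilon-A_1}\to0$ give
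\[
\limsup_{n\to\infty}\PP\big(\delta_\square(A_1,B_{a,b})>2\eta\big)=O(\epsilon/\kappa)\,.
\]
Let $\epsilon\to0$. Since $A_1=G/\zeta$ and $\zeta\sim c/\sqrt n$, the theorem follows. \qed

\appendix

\section{Proofs of Technical Lemmas}\label{app}

\subsection{Proof of Lemma~\ref{lem:feature}}

By the spectral theorem, $R=\sum_iz_i\otimes z_i$ in $L^2$ for some orthogonal functions $z_i$. For every interval $S$ and every $N$,
\[
\sum_{i\le N}\Big(\frac1{|S|}\int_Sz_i\Big)^2\le\frac{R[\one_S]}{|S|^2}\le r\,.
\]
Shrink $S$ to a common Lebesgue point of the $z_i$, and then let $N\to\infty$. This gives $\sum_iz_i(x)^2\le r$ almost everywhere. So the series for $R$ also converges almost everywhere, and we may take $z=(z_i)_i$. The remaining claims follow from $\ip{z}{z'}^j=\ip{z^{\otimes j}}{(z')^{\otimes j}}$. \qed

\subsection{Proof of Lemma~\ref{lem:curve}}

Let $T(x)=x\coth(x/2)$. Differentiating \eqref{eq:param} gives
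\[
\frac{x\gamma'(x)}{\gamma(x)}=1-\frac{2x}{e^x-1}-2h(x)\,,\qquad h(x)=\frac{x\,(T(x)-1)}{\cosh x-1}\,.
\]
This tends to $-\infty$ at $0$ and to $1$ at $\infty$, and $x/(e^x-1)$ is decreasing. So for the first claim it suffices to show that $h$ is decreasing. We have
\[
(\log h)'=\frac1x-\coth\frac x2+\frac{T'}{T-1}\,,\qquad T\ge\max(2,x)\,,\qquad T'=\coth\frac x2-\frac x{\cosh x-1}\in(0,1)\,.
\]
For $x\le2.7$ we have $\cosh x-1<x^2$, so $(\log h)'\le1/x-x/(\cosh x-1)<0$. For $x\ge2.7$ we have $(\log h)'\le1/x-1+1/(x-1)<0$.

For the second claim, differentiate \eqref{eq:crit} along the curve:
\[
H\binom{a'}{b'}=-\gamma'\binom{(a^2+b^2)/2}{ab}\,.
\]
Multiply by the adjugate of $H$ and use $b'/b-a'/a=1$. The terms containing $g$ cancel, which leaves
\[
\det H=\gamma'\cdot\Big(\frac{a^2+b^2}{2ab}-1\Big)=(\cosh x-1)\,\gamma'\,.\tag*{\qedsymbol}
\]

\end{document}
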